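\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\HH}{\mathfrak H}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Multisections of the universal abelian variety]{Classification of the finite multisections of small degree of the universal abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
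\subjclass[2020]{Primary: 14K10; Secondary: 11G10, 11F75, 14E20}
\keywords{Abelian varieties, torsion points, multisections, ramified covers, Mordell--Weil group.}

\begin{abstract}
We classify the ways of choosing algebraically $d$ points, which are allowed to collide, on every complex principally polarized abelian variety of dimension $g$, for $d<6^m\,m!$ and $m=\lfloor (g-1)/2\rfloor$. In this range all the points are torsion points. In particular, for $g\ge 19$ the smallest choice other than the origin consists of the $2^{2g}-1$ points of order two. We deduce that the universal abelian variety has no section of infinite order over a smooth finite cover of the moduli stack of degree less than $6^m\,m!$, however the cover is ramified.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cA_g$ be the moduli stack of complex principally polarized abelian varieties of dimension $g$, and let $\cX_g\to\cA_g$ be the universal family. A \emph{finite multisection} is a non-empty reduced closed substack $Z\subset\cX_g$ which is finite over $\cA_g$ and whose irreducible components all dominate $\cA_g$. Thus $Z$ assigns a finite set of points to every principally polarized abelian variety, algebraically in moduli and compatibly with isomorphisms. Its degree is the number of points on a general fibre. On special fibres the points may collide.

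The basic examples are the multisections $T_n$ formed by the points of exact order $n$. They satisfy
$$
\deg T_n=n^{2g}\prod_{p\mid n}\left(1-p^{-2g}\right).
$$
We say that $Z$ is \emph{torsion} if it is contained in a finite union of the $T_n$.

When the points never collide, the situation is well understood. Shioda \cite{Shioda} for $g=1$, and Silverberg \cite{Silverberg} in general, proved that the universal family has a finite Mordell--Weil group over every cover of $\cA_g$ defined by a level structure. Mok and To \cite{MokTo} gave a differential-geometric approach to such theorems. By the congruence subgroup property, it follows that for $g\ge2$ every \'etale multisection is torsion. The corresponding problem of choosing distinct points on every smooth plane cubic was raised by Farb (see \cite[\S 3]{Farb}), and has been studied in the continuous category in \cite{Chen,BC,Yao,Cubics}.

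Once ramification is allowed, there are finite multisections that are not torsion (Proposition \ref{upper}). The problem is then to know in which degree they first appear. Since the branch divisor is arbitrary, the fundamental group of $\cA_g$ no longer controls the cover. The related restrictions on covers of low degree hold in a range comparable to a dimension. For instance, Lazarsfeld \cite{Laz} proved that a smooth finite cover of $\PP^n$ of degree at most $n$ has first Betti number zero, and the lower bounds of Voisin \cite{Voisin} and Martin \cite{Martin} for the gonality of curves on a very general abelian variety are linear in $g$. We know of no published classification of ramified multisections of $\cX_g$ for large $g$.

We obtain such a classification in a range that grows faster than any exponential in $g$. Throughout the paper $g\ge3$, and
$$
m=\left\lfloor\frac{g-1}{2}\right\rfloor,\qquad D(g)=6^m\,m!=g^{\,g/2+o(g)}.
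$$

\begin{theorem}\label{main1}
Every finite multisection of $\cX_g\to\cA_g$ of degree less than $D(g)$ is a finite union of the multisections $T_n$.
\end{theorem}

This determines the least degree.

\begin{corollary}\label{least}
Let $g\ge19$. A finite multisection other than the zero section has degree at least $2^{2g}-1$, and $T_2$ is the only one of that degree.
\end{corollary}

The second result extends the theorem of Shioda and Silverberg to ramified covers, with no condition on the branch divisor.

\begin{theorem}\label{main2}
Let $\mathcal B$ be a smooth connected stack and $\mathcal B\to\cA_g$ a finite, representable, surjective morphism of degree $d$. If $d<D(g)$, then every rational section of $\cX_g\times_{\cA_g}\mathcal B\to\mathcal B$ has finite order. If $g\ge19$ and $d<2^{2g}-1$, then the only rational section is zero.
\end{theorem}

There is a similar statement for curves. Denote by $\theta$ the class of the polarization.

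\begin{theorem}\label{main3}
Let $C\subset\cX_g$ be a non-empty reduced closed substack of pure dimension $\dim\cA_g+1$, all of whose fibres over $\cA_g$ have dimension one. Then the general fibre of $C$ has degree at least $D(g)/6$ with respect to $\theta$.
\end{theorem}

\begin{remark}
Our proofs use that the choice is made on every abelian variety. The closure of a closed point of the generic fibre of $\cX_g$ can have fibres of positive dimension, and we do not prove the bound $D(g)$ for such points. Likewise, Theorem \ref{main3} gives no bound for a curve on one very general abelian variety. Nor do we claim that $D(g)$ is sharp: the upper bound of Proposition \ref{upper} is $e^{O(g^2)}$.
\end{remark}

The degree of a multisection is at least the length of the orbit of any of its points under the automorphism group of the fibre. By itself this classical observation gives nothing, because all the points may go to the origin on a fibre with many automorphisms. The main step is to show that this cannot happen on all the products $A'\times A_0$, where $A_0$ is fixed and $A'$ varies: a non-torsion multisection sweeps out the whole of $A_0$ (Proposition \ref{onto}). We detect this by an intersection number. Borel's theorem on stable cohomology allows us to compute that number on a Hecke translate in general position, where it is positive by the theorem of Andr\'e, Corvaja, Zannier and Gao on the Betti map.

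\subsubsection*{Notation}
All varieties are defined over $\CC$, and cohomology has real coefficients. We put
$$
N=\frac{g(g+1)}2,\qquad h=g-m.
$$
Thus $2m<g$ and $1\le m<h$. We write $\HH_g$ for the Siegel upper half space, and identify its tangent spaces with the space $\Sym_g(\CC)$ of symmetric matrices. Automorphisms of a polarized abelian variety preserve the origin and the polarization.

\section{The universal family}

For $\tau\in\HH_g$ let $A_\tau=\CC^g/(\Z^g+\tau\Z^g)$, and let $\cU\to\HH_g$ be the family of these tori. The group $\Gamma=\Sp_{2g}(\Z)$ acts on $\cU$, and the stabilizer of $\tau$ acts on the fibre $A_\tau$ as $\Aut(A_\tau)$. Dividing by the principal congruence subgroup $\Gamma(3)$, we get an abelian scheme
$$
\pi\,:\,X\longrightarrow M
$$
over a smooth irreducible quasi-projective variety of dimension $N$. The stacks $\cX_g$ and $\cA_g$ are the quotients of $X$ and $M$ by $\Delta=\Gamma/\Gamma(3)\simeq\Sp_{2g}(\mathbb F_3)$. For a morphism $S\to M$ we put $X_S=X\times_MS$.

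\subsection{Families of subvarieties}
An \emph{$r$-family} is a non-empty reduced closed subvariety $Y\subset X$ of pure dimension $N+r$ whose fibres over $M$ have dimension at most $r$. Every component of $Y$ then maps onto $M$, and every fibre $Y_\tau\subset A_\tau$ has pure dimension $r$. A $0$-family is \emph{torsion} if it is contained in $X[n]$ for some $n\geq1$.

We say that $Y$ is \emph{invariant} if it is stable under $\Delta$. In that case $Y_\tau$ is stable under $\Aut(A_\tau)$ for every $\tau$. The finite multisections of the introduction are the invariant $0$-families, and the substacks of Theorem \ref{main3} are the invariant $1$-families.

\begin{lemma}\label{pullback}
Let $Y$ be an $r$-family, $S$ a smooth connected variety and $S\to M$ a morphism. Then the pull-back to $X_S$ of the cohomology class of $Y$ is the class of an effective cycle $[Y_S]$ with support $Y\times_MS$.
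\end{lemma}

\begin{proof}
The map $X_S\to X$ is a morphism of smooth varieties and $Y$ has pure codimension $g-r$. So every component of $Y\times_MS$ has dimension at least $\dim S+r$, and the bound on the fibres gives equality. The intersection is therefore proper, and each component occurs with positive multiplicity \cite[\S7.1, \S8.1]{Fulton}. The compatibility with cohomology classes is in \cite[\S19.2]{Fulton}.
\end{proof}

Take $S$ to be a point. Since $M$ is connected, the number $\deg Y=\theta^r\cdot[Y_\tau]$ does not depend on $\tau$. It is the degree of the general fibre, which is reduced. In particular, for every $\tau$,
\begin{equation}\label{count}
\sum_{F}\theta^r\cdot F\le\deg Y,
\end{equation}
where $F$ runs over the irreducible components of $Y_\tau$. For $r=0$ this says that every fibre has at most $\deg Y$ points.

\begin{lemma}\label{slice}
Let $Y$ be an $r$-family with $r\ge1$. Then $Y$ contains a $0$-family which is not torsion and has degree at most $(6N)^r\deg Y$.
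\end{lemma}

\begin{proof}
The Poincar\'e bundle gives a line bundle on $X$ with class $2\theta$ on the fibres. Its cube, twisted by a sufficiently ample bundle from $M$, defines an immersion of $X$ in a projective space. Let $\mathcal F$ be the vector space of forms of degree $N$ on that projective space.

Any $N+1$ distinct points impose independent conditions on $\mathcal F$. Hence the forms vanishing on a given component of a fibre of $Y$ have codimension at least $N+1$. As $\dim M=N$, there is a dense open set $\mathcal F^\circ\subset\mathcal F$ of forms that vanish on no component of any fibre. Each $F\in\mathcal F^\circ$ cuts out on $Y$ an $(r-1)$-family of degree at most $6N\deg Y$.

Let $Y_1$ be a component of $Y$. The pairs $(F,y)\in\mathcal F\times Y_1$ with $F(y)=0$ form a vector bundle over $Y_1$. It maps onto $\mathcal F$, because the fibres of $Y_1$ are projective of positive dimension. So the points of $Y_1$ at which some $F\in\mathcal F^\circ$ vanishes form a dense open set. This set contains a point of infinite order, since each fibre has only countably many torsion points. We can therefore choose the $(r-1)$-family to contain a point of infinite order. Repeating this $r$ times proves the lemma.
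\end{proof}

\subsection{Betti coordinates}
Write a point of $\CC^g$ lying over $\tau$ as $z=a+\tau b$, with $a,b\in\R^g$. The \emph{Betti coordinates} $(a,b)$ identify $\cU$ with $\HH_g\times V/\Z^{2g}$, where $V=\R^{2g}$. In these coordinates $\Gamma$ acts on $V$ by a representation isomorphic over $\Z$ to the standard one. The closed form
\begin{equation}\label{betti}
\theta=\sum_{j=1}^g da_j\wedge db_j=\frac i2\,{}^t(dz-d\tau\,b)\,(\operatorname{Im}\tau)^{-1}\wedge\overline{(dz-d\tau\,b)}
\end{equation}
descends to $X$ and represents the polarization on each fibre. It is the semipositive $(1,1)$-form used by Mok \cite{Mok}.

Let $z:U\to\CC^g$ be a holomorphic function on an open set $U\subset\HH_g$, viewed as a local section of $\cU$, with Betti coordinates $a(\tau),b(\tau)$. For $\tau\in U$ consider the complex linear map
$$
\delta_\tau\,:\,\Sym_g(\CC)\longrightarrow\CC^g,\qquad \delta_\tau(\xi)=dz(\xi)-\xi\, b(\tau)=da(\xi)+\tau\,db(\xi).
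$$
The \emph{Betti map} $\tau\mapsto(a(\tau),b(\tau))$ has real rank $2g$ exactly where $\delta_\tau$ is surjective. By (\ref{betti}), the form $z^*\theta$ is positive definite on a complex subspace of the tangent space at $\tau$ exactly when $\delta_\tau$ is injective on that subspace.

We need the following special case of the results of Andr\'e, Corvaja and Zannier \cite{ACZ} and of Gao \cite[Theorem 1.1]{Gao}. Their hypotheses hold because the geometric generic fibre has endomorphism ring $\Z$ and $N\ge g$.

\begin{theorem}[\cite{ACZ,Gao}]\label{rank}
Let $B$ be a smooth irreducible variety with a dominant morphism to $M$. The Betti map of a section of infinite order of $X_B\to B$ has real rank $2g$ at some point.
\end{theorem}

\begin{corollary}\label{branch}
Let $Z$ be a $0$-family which is not torsion. Then there are an open set $U\subset\HH_g$, a holomorphic local section $z$ over $U$ with values in $Z$, and a point $\tau_0\in U$ such that $\delta_{\tau_0}$ is surjective.
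\end{corollary}

\begin{proof}
Some component of $Z$ is contained in no $X[n]$. Let $B$ be a dense open subset of this component which is \'etale over $M$, and apply Theorem \ref{rank} to the tautological section of $X_B$.
\end{proof}

\section{The cohomology class of a multisection}

The next theorem is due to Borel \cite{Borel1,Borel2}. For the range $j<g$, which does not depend on the coefficients, see Tshishiku \cite{Tshishiku} and also \cite[Theorem 3.2]{Hain}.

\begin{theorem}[\cite{Borel1,Borel2,Tshishiku}]\label{borel}
Let $g\ge3$ and $j<g$. Then $H^j(M,L)=0$ for the local system $L$ attached to any non-trivial irreducible algebraic representation of $\Sp_{2g}(\R)$. Moreover, every class in $H^j(M,\R)$ is represented by an $\Sp_{2g}(\R)$-invariant form on $\HH_g$.
\end{theorem}

Call a differential form on $X_S$ \emph{flat} if, locally on $S$, it is a polynomial in the $da_j$ and $db_j$ with constant coefficients. A flat form is closed. The powers of $\theta$ are always flat, and there can be other flat forms when $S$ maps to a special subvariety of $M$.

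\begin{proposition}\label{formula}
Let $Z$ be a $0$-family. There is an $\Sp_{2g}(\R)$-invariant $2m$-form $\omega_Z$ on $\HH_g$ with the following property. For every smooth connected projective variety $S$ of dimension $m$, every morphism $f:S\to M$ and every flat $2m$-form $\phi$ on $X_S$,
$$
\int_{[Z_S]}\phi=\left(\int_Sf^*\omega_Z\right)\left(\int_{A}\theta^{\,g-m}\wedge\phi\right),
$$
where $A$ is any fibre of $X_S\to S$.
\end{proposition}

\begin{proof}
We use Lieberman's decomposition (see \cite{DM}). Multiplication by $2$ acts as the scalar $2^j$ on $R^j\pi_*\R=\bigwedge^jV^*$. So for any smooth $T\to M$ the Leray spectral sequence of $X_T\to T$ degenerates, and
$$
H^k(X_T)=\bigoplus_{i+j=k}H^i\Big(T,{\textstyle\bigwedge^j}V^*\Big),
$$
where the summand of index $j$ is the eigenspace of $[2]^*$ for $2^j$. Being a decomposition into eigenspaces, it is compatible with pull-backs and cup products.

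Write the class of $Z$ in $H^{2g}(X)$ as $\sum_i\zeta_i$, with $\zeta_i\in H^i(M,\bigwedge^{2g-i}V^*)$. The representation $\bigwedge^{2g-2m}V^*$ is the direct sum of the line $\R\,\theta^{g-m}$ and of non-trivial irreducible representations. Since $2m<g$, Theorem \ref{borel} gives an invariant form $\omega_Z$ such that
$$
\zeta_{2m}=[\pi^*\omega_Z\wedge\theta^{\,g-m}].
$$

By Lemma \ref{pullback}, the integral of $\phi$ over $[Z_S]$ is $\sum_i\int_{X_S}f^*\zeta_i\cup[\phi]$. We have $[2]^*\phi=2^{2m}\phi$, so
$$
f^*\zeta_i\cup[\phi]\in H^i\Big(S,{\textstyle\bigwedge^{2g-i+2m}}V^*\Big).
$$
For $i<2m$ the exterior power is zero. For $i>2m$ the degree exceeds the real dimension of $S$. Only $i=2m$ remains, and integration along the fibres gives the formula.
\end{proof}

\section{Families with a constant factor}

Fix a principally polarized abelian variety $A_0$ of dimension $m$, with period matrix $\sigma\in\HH_m$. Let $M'$ be the analogue of $M$ in dimension $h$. The map $\tau'\mapsto\diag(\tau',\sigma)$ induces a morphism $\iota:M'\to M$, which sends $A'$ to $A'\times A_0$. Put
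$$
\tau_1=\diag(i1_h,\sigma),\qquad P=\{\diag(t_1,\dots,t_m,0,\dots,0)\;|\;t_k\in\CC\}\subset\Sym_g(\CC).
$$
Since $m<h$, the space $P$ is tangent to $\HH_h\times\{\sigma\}$.

\subsection{A compact subvariety}
We use the standard construction of compact subvarieties from the Satake compactification, with a prescribed tangent space.

\begin{lemma}\label{compact}
There is a smooth connected projective subvariety $S\subset M'$ of dimension $m$ which passes through the image $x$ of $i1_h$ and has tangent space $P$ at $x$.
\end{lemma}

\begin{proof}
Let $N'=\dim M'$. The Satake compactification of $M'$ is projective, and its boundary has dimension $N'-h$ (see \cite{BB}). Let $\Sigma$ be the first order neighbourhood of $x$ in the directions of $P$. In a sufficiently large degree, the hypersurfaces containing $\Sigma$ generate its ideal sheaf.

Intersect the compactification with $N'-m$ general such hypersurfaces. Their differentials at $x$ are independent and cut out $P$. Away from $x$ the linear system has no base points. So the intersection misses the boundary, because $N'-m>N'-h$, and it is smooth of dimension $m$ by Bertini's theorem. We take for $S$ its connected component through $x$.
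\end{proof}

For the rest of this section $S$ is as in Lemma \ref{compact}, and $f:S\to M$ is the restriction of $\iota$.

\subsection{Hecke translates}

\begin{lemma}\label{positive}
If the $0$-family $Z$ is not torsion, then $\int_Sf^*\omega_Z>0$.
\end{lemma}

\begin{proof}
Take $U$, $z$ and $\tau_0$ as in Corollary \ref{branch}. Consider the following open condition on an element $\gamma\in\Sp_{2g}(\R)$:
\begin{equation}\label{good}
\gamma\tau_1\in U\qquad\mbox{and}\qquad\mbox{$\delta_{\gamma\tau_1}$ is injective on $d\gamma_{\tau_1}(P)$.}
\end{equation}

We first show that some $\gamma$ satisfies it. An element $\gamma_1$ of the subgroup $\Sp_{2m}(\R)$ acting on the second block moves $\tau_1$ to $i1_g$, and its differential is the identity on $P$. Choose $\gamma_0$ with $\gamma_0(i1_g)=\tau_0$, and let $\delta=\delta_{\tau_0}\circ d\gamma_0$, which is surjective. The stabilizer of $i1_g$ is the unitary group $\mathrm U(g)$, and it acts on the tangent space by $\xi\mapsto u\,\xi\,{}^tu$. If $u$ has columns $u_1,\dots,u_g$, then it carries $P$ to the span of $u_1{}^tu_1,\dots,u_m{}^tu_m$. Now
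$$
\Psi(u)=\delta(u_1{}^tu_1)\wedge\dots\wedge\delta(u_m{}^tu_m)
$$
is a polynomial map on the space of complex $g\times g$ matrices. It is not identically zero, because the matrices $v\,{}^tv$ span $\Sym_g(\CC)$ and $\delta$ has rank $g\ge m$. Since $\mathrm U(g)$ is Zariski dense in the space of complex matrices, $\Psi(u)\ne0$ for some unitary $u$. Then $\gamma_0u\gamma_1$ satisfies (\ref{good}).

The group $\Sp_{2g}(\Q)$ is dense in $\Sp_{2g}(\R)$, so we may fix $\gamma\in\Sp_{2g}(\Q)$ satisfying (\ref{good}). Let
$$
M_\gamma=\left(\Gamma(3)\cap\gamma^{-1}\Gamma(3)\gamma\right)\backslash\HH_g.
$$
The identity of $\HH_g$ and the map $\gamma$ induce finite \'etale morphisms $p,q:M_\gamma\to M$. Let $S_\gamma$ be the fibre product of $f$ and $p$, and let $f_\gamma:S_\gamma\to M$ be its projection to $M_\gamma$ followed by $q$. The variety $S_\gamma$ is smooth and projective, and it covers $S$ with degree $\deg p$.

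The invariance of $\omega_Z$ gives $q^*\omega_Z=p^*\omega_Z$. Apply Proposition \ref{formula} to $f_\gamma$ on each component of $S_\gamma$, with $\phi=\theta^m$. Since $\theta^g$ has integral $g!$ on a fibre,
\begin{equation}\label{hecke}
\int_{[Z_{S_\gamma}]}\theta^m=g!\int_{S_\gamma}f_\gamma^*\omega_Z=g!\,(\deg p)\int_Sf^*\omega_Z.
\end{equation}

Finally, let $\widetilde S\subset\HH_g$ be a small piece of the lift of $S$ through $\tau_1$. Then $\gamma\widetilde S$ is a local lift of $f_\gamma$. The restriction of $z$ to $\gamma\widetilde S$ gives a complex submanifold of dimension $m$ of the support of $[Z_{S_\gamma}]$. By (\ref{good}), the form $\theta$ is positive definite on this submanifold near the point over $\gamma\tau_1$. As the cycle is effective and $\theta$ is semipositive everywhere, the left side of (\ref{hecke}) is positive.
\end{proof}

\subsection{Projection to the constant factor}

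\begin{proposition}\label{onto}
Let $Z$ be a $0$-family which is not torsion, and let $y\in A_0$. Then there are $\tau'\in\HH_h$ and $y'\in A_{\tau'}$ such that, for $\tau=\diag(\tau',\sigma)$,
$$
(y',y)\in Z_\tau\subset A_{\tau'}\times A_0.
$$
\end{proposition}

\begin{proof}
The abelian scheme $X_S$ is the product of an abelian scheme of relative dimension $h$ and of $A_0$. Accordingly $\theta=\theta'+\theta_0$, where $\theta_0$ is pulled back by the projection $\pr:X_S\to A_0$. The form $\theta_0^m$ is flat, and on a fibre
$$
\int_A\theta^{\,h}\wedge\theta_0^m=\int_A(\theta')^h\wedge\theta_0^m=h!\,m!.
$$
By Proposition \ref{formula} and Lemma \ref{positive}, the integral of $\theta_0^m$ over $[Z_S]$ is positive. Therefore the image of $Z\times_MS$ under $\pr$ has dimension $m$. This image is closed, because $S$ is projective, so it is all of $A_0$.
\end{proof}

\section{Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}}

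Let $E$ be the elliptic curve with $j$-invariant $0$, so that $\Aut(E)=\mu_6$. We take $A_0=E^m$ with the product polarization. The group
$$
W=\mu_6^m\rtimes\mathfrak S_m,\qquad |W|=D(g),
$$
acts faithfully on $A_0$ and preserves the polarization. The points with trivial stabilizer form a dense open subset of $A_0$, and we fix such a point $y$. Letting $W$ act trivially on the first factor, we regard it as a subgroup of $\Aut(A'\times A_0)$ for every $A'$.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $Z$ be an invariant $0$-family. Suppose first that $Z$ is not torsion. By Proposition \ref{onto}, some fibre $Z_\tau\subset A_{\tau'}\times A_0$ contains a point $(y',y)$. This fibre is stable under $W$, so it has at least $|W|$ points. By (\ref{count}) we get $\deg Z\ge D(g)$.

So if $\deg Z<D(g)$, then $Z\subset X[n]$ for some $n$. Since $X[n]$ is finite \'etale over $M$, the variety $Z$ is a union of its connected components. In Betti coordinates, the preimage of $Z$ in $\cU$ is then $\HH_g\times F$ for a finite $\Gamma$-stable set $F\subset(\Q/\Z)^{2g}$. The group $\Gamma$ is transitive on the elements of $(\Q/\Z)^{2g}$ of any given order. Hence $Z$ is a union of some of the $T_n$.
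\end{proof}

\begin{proof}[Proof of Corollary \ref{least}]
We have $6^9\,9!>3\cdot10^{12}>16^{10}$, and by induction $6^m\,m!>16^{m+1}$ for all $m\ge9$. Since $g\le2m+2$, this gives $D(g)>2^{2g}$ for $g\ge19$. It remains to apply Theorem \ref{main1}, noting that $\deg T_2=2^{2g}-1$ and that $\deg T_n>2^{2g}$ for $n\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The fibre product $B=\mathcal B\times_{\cA_g}M$ is a smooth variety of pure dimension $N$ with an action of $\Delta$, and it is finite of degree $d$ over $M$. A rational section over $\mathcal B$ gives a $\Delta$-equivariant rational section $s$ of $X_B\to B$.

Let $B'\subset X_B$ be the closure of the image of $s$. The morphism $B'\to B$ is proper and birational, and $B$ is smooth. So its fibres of positive dimension are covered by rational curves \cite[Proposition 1.3]{KM}. These fibres lie in abelian varieties, which contain no rational curves. Thus $B'\to B$ is finite, hence an isomorphism, and $s$ is defined everywhere.

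The image of $s$ in $X$ is then an invariant $0$-family of degree at most $d$. Both assertions follow from Theorem \ref{main1} and Corollary \ref{least}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Regard $C$ as an invariant $1$-family. By Lemma \ref{slice} it contains a $0$-family which is not torsion. Proposition \ref{onto} does not require invariance, so some fibre $C_\tau\subset A_{\tau'}\times A_0$ contains a point $(y',y)$. Let $C_1$ be a component of $C_\tau$ through this point, and let $C'\subset C_\tau$ be the union of its translates under $W$. By (\ref{count}) it is enough to show that $\theta\cdot C'\ge|W|/6$. There are two cases.

$\bullet$ The projection of $C_1$ to $A_0$ is the point $y$. Then $C'$ has $|W|$ components, and $\theta\cdot C'\ge|W|$.

$\bullet$ The projection of $C_1$ to $A_0$ is a curve. Consider the morphism
$$
\psi\,:\,A_{\tau'}\times A_0\longrightarrow A_0/W=\Sym^m(E/\mu_6)\simeq\PP^m.
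$$
The pull-back of a hyperplane has class $6\theta_0$. The image $\psi(C')=\psi(C_1)$ is an irreducible curve. Since the projection of $C_1$ contains $y$, its general point has trivial stabilizer in $W$. Hence $C'\to\psi(C')$ has degree at least $|W|$, and
$$
6\,\theta\cdot C'\ge6\,\theta_0\cdot C'\ge|W|\deg\psi(C')\ge|W|.\qedhere
$$
\end{proof}

\section{Multisections of infinite order}

Some bound on the degree is necessary in Theorem \ref{main1}.

\begin{proposition}\label{upper}
There is a finite multisection of $\cX_g\to\cA_g$ which is not torsion and has degree at most $3^{2g^2+g}\,(6N)^g\,g!$.
\end{proposition}

\begin{proof}
The variety $X$ is a $g$-family of degree $g!$. By Lemma \ref{slice} it contains a $0$-family which is not torsion and has degree at most $(6N)^g\,g!$. The union of its translates under $\Delta$ is invariant, and $|\Delta|<3^{2g^2+g}$.
\end{proof}

Thus the least degree $d(g)$ of a finite multisection which is not torsion satisfies
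$$
\left(\tfrac12+o(1)\right)g\log g\le\log d(g)\le\left(2\log3+o(1)\right)g^2.
$$

\section{Examples}

\begin{example}
Corollary \ref{least} fails for elliptic curves. The zeros of the Weierstrass function, that is, the points with $x=0$ on $y^2=4x^3-g_2x-g_3$, form a finite multisection of degree $2$. The two points collide when $g_3=0$. Hence this multisection is not torsion, although its degree is smaller than $\deg T_2=3$.
\end{example}

\begin{example}
Theorem \ref{main2} applies to ramified covers of every degree $d$ with $2\le d<D(g)$. If $k$ is sufficiently divisible, the Siegel modular forms of level one and weight $dk$ have no common zero. By Bertini's theorem a general such form has a smooth divisor on $M$. Extracting its $d$-th root gives a smooth connected cover of $\cA_g$ of degree $d$, whose branch divisor has arbitrarily large weight.
\end{example}

Table \ref{values} compares $D(g)$ with the degrees of the first torsion multisections, rounded to two digits. Its last column is the exact number of finite multisections of degree less than $D(g)$, by Theorem \ref{main1}. For instance, in dimension $101$ they are the seven non-empty unions of $T_1$, $T_2$ and $T_3$.

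\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$g$ & $D(g)$ & $\deg T_2$ & $\deg T_3$ & $\deg T_4$ & number\\
\hline
$11$ & $9.3\cdot10^{5}$ & $4.2\cdot10^{6}$ & $3.1\cdot10^{10}$ & $1.8\cdot10^{13}$ & $1$\\
\hline
$19$ & $3.7\cdot10^{12}$ & $2.7\cdot10^{11}$ & $1.4\cdot10^{18}$ & $7.6\cdot10^{22}$ & $3$\\
\hline
$101$ & $2.5\cdot10^{103}$ & $6.4\cdot10^{60}$ & $2.4\cdot10^{96}$ & $4.1\cdot10^{121}$ & $7$\\
\hline
\end{tabular}
\medskip
\caption{Finite multisections of degree less than $D(g)$.}\label{values}
\end{table}

\end{document}
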